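\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\numberwithin{equation}{section}

\newcommand{\thmref}[1]{Theorem~\ref{#1}}
\newcommand{\propref}[1]{Proposition~\ref{#1}}
\newcommand{\lemref}[1]{Lemma~\ref{#1}}
\newcommand{\secref}[1]{\S\ref{#1}}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newcommand{\T}{\mathcal{T}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\B}{\mathcal{B}}
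\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\QF}{\mathcal{QF}}
\newcommand{\PSL}{\mathrm{PSL}_2\mathbb{C}}
\newcommand{\SL}{\mathrm{SL}_2\mathbb{C}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hyp}{\mathbb{H}}
\newcommand{\Chat}{\widehat{\mathbb{C}}}
\newcommand{\from}{\colon}
\newcommand{\ep}{\epsilon}
\newcommand{\Teich}{Teichm\"uller }

\begin{document}

\title[Where holonomy is a covering]{Holonomy Is a Covering Away from Limits of Simple Parabolics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The holonomy map of complex projective structures on a closed surface is
a local biholomorphism, but Hejhal showed that it is not a covering map.
We determine where the covering property fails: this happens exactly at
the limits of representations for which some simple closed curve is
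parabolic. We also show that a path of projective structures with
convergent holonomy can diverge only if the hyperbolic surfaces from
which they are grafted diverge.

The same method identifies the largest open set of non-elementary,
liftable characters on which the mapping class group acts properly
discontinuously. Finally, we answer a question of Choi, Dumas and Rafi:
grafting along a nonzero lamination without closed leaves has no
holomorphic extension to quasi-Fuchsian space.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus at least two, and let
$\P(S)$ be the space of marked complex projective structures on $S$. Each
such structure has a holonomy representation $\pi_1(S)\to\PSL$, and so
determines a point in the variety $\X(S)$ of characters of
representations that lift to $\SL$. The resulting map
$$\hol\from\P(S)\to\X(S)$$
is a local biholomorphism \cite{hejhal}, \cite{hubbard}, and its image is
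the open set $\X'(S)$ of non-elementary characters \cite{GKM}. Hejhal
\cite{hejhal} found that it is not a covering of its image. (See
\cite{survey} for background.)

In this paper we locate the failure of the covering property. Say that a
simple closed curve $\gamma$ is \emph{parabolic} for $\rho$ if
$\tr^2\rho(\gamma)=4$, which includes the case $\rho(\gamma)=1$. Say that
it is \emph{loxodromic} if $\tr^2\rho(\gamma)\notin[0,4]$. Simple closed
curves are always assumed to be essential.

\begin{introthm}\label{thm:Main}
For an open set $U\subset\X'(S)$, the following are equivalent.
\begin{enumerate}
\item The map $\hol\from\hol^{-1}(U)\to U$ is a covering.
\item No simple closed curve is parabolic for any $\rho\in U$.
\item Every simple closed curve is loxodromic for every $\rho\in U$.
\end{enumerate}
\end{introthm}

Thus the points of $\X'(S)$ that have no evenly covered neighborhood form
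the set
$$\B(S)=\overline{\bigcup_{\gamma\text{ simple}}
\big\{\rho\in\X'(S):\tr^2\rho(\gamma)=4\big\}},$$
where the closure is taken in $\X'(S)$. The representations in the
theorem need not be discrete or faithful, and no condition is placed on
non-simple curves.

Kapovich asked how a path in $\P(S)$ behaves if it diverges while its
holonomy converges (\cite{kapovich}, \cite[\S12]{GKM}; see also
\cite{baba-neck}). Recall that, by a theorem of Thurston, every projective
structure can be written uniquely as a grafting $\Gr(\lambda,X)$, where
$X$ is a point of \Teich space $\T(S)$ and $\lambda\in\ML(S)$ is a
measured lamination. Along a fiber of $\hol$ it is common for $\lambda$
to diverge while $X$ stays bounded. Along a path this cannot happen:

\begin{introthm}\label{thm:Paths}
Let $Z_t=\Gr(\lambda_t,X_t)$, $0\le t<1$, be a path in $\P(S)$ whose
holonomy converges to $\rho\in\X(S)$ as $t\to1$. If $Z_t$ does not
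converge, then $X_t$ tends to infinity in $\T(S)$, and $\rho$ is either
elementary or a point of $\B(S)$. Conversely, the non-elementary limits
$\rho$ of such paths are dense in $\B(S)$.
\end{introthm}

The proof of \thmref{thm:Main} has three parts. The first
(\secref{sec:Inverse}) is an inverse function theorem for $\hol$ whose
constants do not depend on the grafting lamination.

\begin{introthm}\label{thm:Inverse}
For every compact set $K\subset\T(S)$ there are a compact set
$\K\subset\X'(S)$ and a number $\delta>0$ with the following property.
If $Z=\Gr(\lambda,X)$, with $X\in K$ and $\lambda\in\ML(S)$ arbitrary,
then $\hol(Z)\in\K$, and $\hol$ has a holomorphic section through $Z$
defined on the $\delta$--neighborhood of $\hol(Z)$.
\end{introthm}

The second part (\secref{sec:Stable}) removes the restriction $X\in K$.
On a ball where no simple closed curve is parabolic, we show that the
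translation lengths of all simple closed curves have a common positive
lower bound. The reason is that the twist flow of a very short curve is
very slow. It therefore stays in the ball long enough to make some other
simple curve parabolic. As a result, a mapping class carries $X$ into a
fixed compact set, and the mapping classes used for this purpose are
equicontinuous on the ball. This gives sections of uniform size through
all points of a fiber.

The third part (\secref{sec:Plumbing}) is the converse. We build sheets of
$\hol$ explicitly by plumbing, and use the Schwarz lemma to show that they
cannot all be continued to a representation for which a simple closed
curve is elliptic. The three parts are assembled in
\secref{sec:Conclusion}.

\subsection*{The action of the mapping class group}
Write $\ell_\rho(\gamma)$ for the translation length of $\rho(\gamma)$ in
$\hyp^3$, and fix $X_0\in\T(S)$. Let $\D(S)$ be the interior of the set
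of $\rho\in\X'(S)$ such that
$$\inf_{\gamma\text{ simple}}\ \frac{\ell_\rho(\gamma)}{\ell_{X_0}(\gamma)}>0.$$
This is a version for closed surfaces of the domains introduced by
Bowditch \cite{bowditch} and Minsky \cite{minsky}. The usual argument
shows that the mapping class group $\Mod(S)$ acts properly discontinuously
on it. In \secref{sec:Mod} we show that it is maximal.

\begin{introthm}\label{thm:Mod}
The action of $\Mod(S)$ on $\D(S)$ is properly discontinuous, and $\D(S)$
contains every invariant open subset of $\X'(S)$ on which the action is
properly discontinuous.
\end{introthm}

If $\QF(S)$ denotes quasi-Fuchsian space, we have
$$\QF(S)\subset\D(S)\subset\X'(S)\setminus\B(S).$$
We do not decide whether these inclusions are strict. By
\thmref{thm:Mod}, the question of whether $\QF(S)$ is the largest domain
of discontinuity in $\X'(S)$ (see \cite{goldman-mcg}, \cite{canary}) is
equivalent to the question of whether $\QF(S)=\D(S)$. The latter is the
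closed-surface form of Bowditch's conjecture.

\subsection*{Grafting quasi-Fuchsian groups}
Choi, Dumas and Rafi \cite{CDR} extended $\Gr(\lambda,\cdot)$
holomorphically from the Fuchsian locus to a neighborhood of it in
$\QF(S)$ that is independent of $\lambda$. They deduced that the conformal
grafting map $\gr(\lambda,\cdot)$ is uniformly Lipschitz. They pointed to
Hejhal's theorem as a possible obstruction to going further, and asked
whether grafting extends to all of $\QF(S)$, or beyond
\cite[\S6.1]{CDR}. In \secref{sec:Grafting} we show that in general it
does not, even at the level of conformal structures.

\begin{introthm}\label{thm:Grafting}
Let $\E\subset\ML(S)$ be the set of laminations $\lambda$ for which
$\gr(\lambda,\cdot)$ extends from the Fuchsian locus to a holomorphic map
$\QF(S)\to\T(S)$. Then $\E$ is closed, and every nonzero element of $\E$
has a closed leaf. For each simple closed curve $\gamma$, we have
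$t\gamma\notin\E$ for all sufficiently small $t>0$.
\end{introthm}

Some condition on closed leaves is needed, since multicurves with weights
in $2\pi\Z$ do belong to $\E$ \cite{goldman-fuchsian}, \cite{ito}.

\subsection*{Related results and references}
That $\hol$ is a covering over $\QF(S)$ follows from Goldman's grafting
theorem \cite{goldman-fuchsian}. The closest earlier work on Kapovich's
question is that of Baba \cite{baba-neck}, who describes the limit of a
path whose conformal structures are pinched along a single loop. His
description is much finer than \thmref{thm:Paths} in that case, whereas
\thmref{thm:Paths} makes no assumption on how the path degenerates. In
\cite{baba-grafting} he compares structures with the same holonomy and
nearby grafting laminations.

\thmref{thm:Inverse} is a quantitative form of the Ehresmann--Thurston
principle. As in \cite{CDR}, uniformity comes from perturbing a developing
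map to a locally quasiconformal one. \thmref{thm:Main} is in the spirit of
Sullivan's stability theorem \cite{sullivan} and of McMullen's theorem
that cusps are dense \cite{mcmullen-cusps}. Gluing projective structures
from hypergeometric equations is a familiar construction; compare
\cite{NRS}. In the direction of \thmref{thm:Mod}, it was known from work
of Souto--Storm \cite{souto-storm} and Lee \cite{lee} that a domain of
discontinuity cannot meet the boundary of $\QF(S)$.

\section{Projective structures, grafting, and twisting}
\label{sec:Background}

This section fixes notation and states the known facts that we use.

\subsection{Deformation spaces}
We embed the affine variety $\X(S)$ in some $\C^N$ and use the induced
distance. A representation is \emph{elementary} if it fixes a point of
$\hyp^3\cup\Chat$ or preserves a pair of points of $\Chat$. The set
$\X'(S)$ is a complex manifold, and the projection to it from the
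non-elementary part of $\Hom(\pi_1(S),\SL)$ is a submersion. On a ball in
$\X'(S)$ we choose lifts to $\SL$ continuously, so that traces are
holomorphic functions. Since $\X'(S)$ is the image of $\P(S)$, it is
connected. In particular each $\tr^2\rho(\gamma)$ is a nonconstant, hence
open, function on it.

Let $\pi\from\P(S)\to\T(S)$ be the holomorphic projection to the
underlying Riemann surface, so that $\gr=\pi\circ\Gr$. The maps $\hol$,
$\pi$ and $\Gr$ commute with the action of $\Mod(S)$. The \Teich metric
$d_\T$ is the Kobayashi metric of $\T(S)$, and the group of
biholomorphisms of $\T(S)$ is discrete \cite{royden}.

\begin{lemma}\label{lem:Compact}
For $\ep,C>0$, the set of $\rho\in\X(S)$ such that
$\ep\le\ell_\rho(\gamma)\le C\ell_{X_0}(\gamma)$ for all simple closed
curves $\gamma$ is a compact subset of $\X'(S)$.
\end{lemma}

\begin{proof}
The set is closed. It is bounded because, by the trace identity, the trace
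of any curve is a polynomial in traces of simple closed curves. It remains
to exclude elementary representations. One that fixes a point of $\hyp^3$
has no loxodromic elements. One that fixes a point of $\Chat$ makes every
separating curve parabolic. One that preserves a pair of points without
fixing them sends one of the standard generators of $\pi_1(S)$ to an
involution.
\end{proof}

\subsection{Grafting and pleated planes}
Let $Z=\Gr(\lambda,X)$, with developing map $D\from\tilde Z\to\Chat$ and
holonomy $\rho$. The surface $Z$ carries a continuous conformal metric,
the \emph{Thurston metric}. There are a $\pi_1(S)$--equivariant collapsing
map $\kappa\from\tilde Z\to\tilde X$ and a $\rho$--equivariant pleated
plane $f\from\tilde X\to\hyp^3$ with the following properties
\cite{kamishima-tan}, \cite{kulkarni-pinkall}, \cite[\S4]{survey}.
\begin{enumerate}
\item[(P1)] The map $f$ is $1$--Lipschitz, and $\kappa$ is $1$--Lipschitz
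for the Thurston metric.
\item[(P2)] At each $z\in\tilde Z$, the Thurston metric is the pullback by
$D$ of the visual metric on $\Chat$ seen from $f(\kappa(z))$.
\end{enumerate}
Here visual metrics are round metrics of curvature $1$. We say that $X$
\emph{dominates} $\rho$ if $\ell_\rho(\gamma)\le\ell_X(\gamma)$ for all
simple closed curves $\gamma$. By (P1), the surface $X$ dominates the
holonomy of $\Gr(\lambda,X)$.

\subsection{Twist flows}
\label{subsec:Twist}
Suppose the simple closed curve $\gamma$ is not parabolic for $\rho$.
Conjugate so that $\rho(\gamma)=\diag(e^{L/2},e^{-L/2})$. The
\emph{complex length} $L$ is locally a holomorphic function of $\rho$,
and $|\re L|=\ell_\rho(\gamma)$. For $t\in\C$, the \emph{twist}
$\Phi_t(\rho)$ is obtained by cutting $S$ along $\gamma$ and regluing with
$\diag(e^{t/2},e^{-t/2})$. Explicitly, one conjugates the representation
on one side if $\gamma$ separates, and multiplies the stable letter if it
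does not. We use three facts.
\begin{enumerate}
\item[(T1)] There is a $\Mod(S)$--invariant holomorphic symplectic form on
$\X'(S)$ for which $\Phi_t$ is the Hamiltonian flow of $L$, for every
$\gamma$ \cite{goldman-flows}, \cite{goldman-complex}.
\item[(T2)] For each curve $\beta$ there is a Laurent polynomial $p_\rho$
such that
$$\tr\Phi_t(\rho)(\tw^n\beta)=p_\rho\big(e^{(t+nL)/2}\big)
\qquad(t\in\C,\ n\in\Z),$$
where $\tw$ is the Dehn twist about $\gamma$ in the appropriate direction.
\item[(T3)] If $\beta$ is a simple closed curve crossing $\gamma$
essentially, then $p_\rho$ is nonconstant for a dense set of $\rho$.
\end{enumerate}
The second is immediate from the definition. For the third, note that
constancy of $p_\rho$ is a complex analytic condition on the connected
manifold $\X'(S)\setminus\{\tr^2\rho(\gamma)=4\}$. It fails at Fuchsian
representations, where twisting makes $\beta$ arbitrarily long.

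\section{Construction of local inverses}
\label{sec:Inverse}

In this section we prove \thmref{thm:Inverse}. The idea is to move each
point of the developing map by a M\"obius transformation that depends only
on the corresponding point of the pleated plane. The grafting lamination
then plays no role in the estimates.

\subsection{Perturbing the developing map}
Regard $v\in\mathfrak{sl}_2\C$ as a vector field on $\Chat$. For
$y\in\hyp^3$, let $|v|_y$ be its maximal length in the visual metric from
$y$. Note that $|\Ad_g v|_{gy}=|v|_y$ for $g\in\PSL$.

\begin{lemma}\label{lem:Perturb}
Let $Z=\Gr(\lambda,X)$, with $D,\rho,\kappa,f$ as above. Let $\rho'$ be a
representation and $g\from\tilde X\to\PSL$ a smooth map such that
\begin{align}
g(\alpha x)&=\rho'(\alpha)\,g(x)\,\rho(\alpha)^{-1}
&&\text{for all }\alpha\in\pi_1(S),\label{eq:Equivariant}\\
|g^{-1}dg(e)|_{f(x)}&\le\tfrac14
&&\text{for all unit vectors }e\in T_x\tilde X.\label{eq:Small}
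\end{align}
Then $D'(z)=g(\kappa(z))\cdot D(z)$ is the developing map of a projective
structure $Z'$ with holonomy $\rho'$. The point $Z'\in\P(S)$ depends
continuously on $\rho'$ and $g$, where $g$ varies in the $C^1$ topology on
compact sets.
\end{lemma}

\begin{proof}
By \eqref{eq:Equivariant}, the map $D'$ is $\rho'$--equivariant. We must
show that it is an orientation-preserving local homeomorphism.

Fix $z_0\in\tilde Z$. Normalize so that $f(\kappa(z_0))$ is the center of
the ball model and $D(z_0)=0$, and use $w=D(z)$ as a coordinate near
$z_0$. By (P2), both the Thurston metric and the visual metric from the
center have the form $(2+o(1))|dw|$ as $w\to0$. Put
$m_w=g(\kappa(z_0))^{-1}g(\kappa(z))$ and $E(w)=m_w(w)$. Then
$$E(w_1)-E(w_2)=\big(m_{w_1}(w_1)-m_{w_1}(w_2)\big)
+\big(m_{w_1}(w_2)-m_{w_2}(w_2)\big).$$
Since $m_w$ tends to the identity, the first term is $(1+o(1))(w_1-w_2)$.
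By (P1), the points $\kappa(z_1)$ and $\kappa(z_2)$ are joined by a
geodesic of length at most $(2+o(1))|w_1-w_2|$. Integrating
\eqref{eq:Small} along this geodesic bounds the second term by
$(\frac14+o(1))|w_1-w_2|$.

Thus $E(w)-w$ is $\frac13$--Lipschitz near $0$. It follows that $E$, and
hence $D'$, is an orientation-preserving bi-Lipschitz homeomorphism near
this point. Moreover, the Beltrami coefficient of $D'$ is bounded by
$\frac12$.

This Beltrami coefficient is $\pi_1(S)$--invariant. By the chain rule, it
depends continuously in $L^\infty$ on the restriction of $g^{-1}dg$ to a
fundamental domain. Solving the Beltrami equation, we find that $\pi(Z')$
and the holomorphic developing map of $Z'$ vary continuously. Therefore
$Z'$ does as well.
\end{proof}

\subsection{Proof of the inverse function theorem}

\begin{proof}[Proof of \thmref{thm:Inverse}]
Represent the points of $K$ by hyperbolic metrics on $S$ that are
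uniformly bi-Lipschitz to a fixed one, and identify their universal covers
with $\tilde S$. Fix a compact fundamental domain $F\subset\tilde S$, a
point $x_0\in F$, and a smooth compactly supported function $\chi$ on
$\tilde S$ with $\sum_{\alpha\in\pi_1(S)}\chi(\alpha^{-1}x)=1$.

Given $Z=\Gr(\lambda,X)$ with $X\in K$, normalize the developing map so
that $f(x_0)$ is a fixed base point of $\hyp^3$, and lift the holonomy to
$\rho\from\pi_1(S)\to\SL$. By (P1), the set $f(F)$ lies in a fixed ball,
and the representations $\rho$ obtained in this way have compact closure
$R_K$ in $\Hom(\pi_1(S),\SL)$. For another representation $\rho'$, define
a matrix-valued function by
$$g(x)=\sum_{\alpha\in\pi_1(S)}\chi(\alpha^{-1}x)\,
\rho'(\alpha)\rho(\alpha)^{-1}.$$
It satisfies \eqref{eq:Equivariant}. Only a fixed finite set of $\alpha$
contributes on $F$. Hence there is $\eta>0$, depending only on $K$, with
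the following property: if $\rho'$ is within $\eta$ of $\rho$ on a fixed
generating set, then on $F$ the matrix $g$ is invertible and its image in
$\PSL$ satisfies \eqref{eq:Small}. By \eqref{eq:Equivariant}, the form
$g^{-1}dg$ transforms by $\Ad_{\rho(\alpha)}$ under $\alpha$, so both
conclusions hold on all of $\tilde S$.

\lemref{lem:Perturb} now gives a continuous map $\rho'\mapsto Z(\rho')$ on
the $\eta$--neighborhood of $\rho$, such that $Z(\rho)=Z$ and $Z(\rho')$
has holonomy $\rho'$. Every point of $R_K$ lies in one of these
neighborhoods. It is therefore a holonomy representation, and so it is
non-elementary. Thus the image $\K$ of $R_K$ is a compact subset of
$\X'(S)$.

The projection to $\X'(S)$ is a submersion near $R_K$. By compactness,
there is $\delta>0$ such that for each $\rho\in R_K$ this projection has a
continuous section through $\rho$, defined on the $\delta$--neighborhood
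of the character of $\rho$ and taking values within $\eta$ of $\rho$.
Composing with $\rho'\mapsto Z(\rho')$ gives a continuous section of
$\hol$ through $Z$. It is holomorphic because $\hol$ is a local
biholomorphism.
\end{proof}

\section{Representations without simple parabolics}
\label{sec:Stable}

Throughout this section, $U\subset\X'(S)$ is an open set on which no
simple closed curve is parabolic. We fix a holomorphic chart that
identifies a subset of $U$ with a Euclidean ball $B_3$ of radius $3$, and
write $B_r$ for the concentric ball of radius $r$.

\subsection{There are no elliptics}

\begin{lemma}\label{lem:Loxodromic}
Every simple closed curve is loxodromic for every $\rho\in U$.
\end{lemma}

\begin{proof}
Suppose $\gamma$ is not loxodromic for $\rho_0\in U$, so that its complex
length has $\re L(\rho_0)=0$. Choose a simple closed curve $\beta$ that
crosses $\gamma$ essentially. On a ball about $\rho_0$, consider the
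holomorphic functions
$$y_n(\rho)=\tr\rho(\tw^n\beta)=p_\rho\big(e^{nL(\rho)/2}\big),
\qquad n\in\Z.$$
They omit the values $\pm2$, because the curves $\tw^n\beta$ are simple.
They are bounded at $\rho_0$, because $|e^{nL(\rho_0)/2}|=1$. By
Schottky's theorem they are uniformly bounded near $\rho_0$.

On the other hand, $L$ is nonconstant, so by (T3) there are points $\rho$
arbitrarily close to $\rho_0$ at which $\re L\ne0$ and $p_\rho$ is
nonconstant. At such a point the numbers $y_n(\rho)$, $n\in\Z$, are
unbounded. This is a contradiction.
\end{proof}

\subsection{A lower bound for lengths}

\begin{proposition}\label{prop:Lengths}
There are constants $\ep,C>0$ such that, for all simple closed curves
$\gamma$ and all $\rho,\rho'\in B_2$,
$$\ep\le\ell_\rho(\gamma)\le C\,\ell_{\rho'}(\gamma).$$
\end{proposition}

\begin{proof}
By \lemref{lem:Loxodromic}, the complex length of $\gamma$ has a
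holomorphic branch $L$ on $B_3$ with $\re L=\ell_\rho(\gamma)>0$. The
Schwarz lemma for maps to a half-plane gives a constant $C$, independent
of $\gamma$, such that
$$\re L(\rho)\le C\re L(\rho')\quad\text{and}\quad
|dL(\rho)|\le C\re L(\rho')\qquad\text{for }\rho,\rho'\in B_2.$$
This proves the second inequality of the proposition.

For the first, choose a simple closed curve $\beta$ crossing $\gamma$
essentially and, by (T3), a point $\rho\in B_1$ at which $p_\rho$ is
nonconstant. Put $\ell=\ell_\rho(\gamma)$. By (T1) and the bound on $dL$,
the generator of the twist flow has Euclidean norm at most a constant
times $\ell$ on $B_2$. So there is $c>0$, independent of $\gamma$, such
that
\begin{equation}\label{eq:Slow}
\Phi_t(\rho)\in B_2\qquad\text{whenever }t\in\C\text{ and }|t|\le c/\ell.
\end{equation}

A Laurent polynomial with no zero in $\C^*$ is a monomial. Since $p_\rho$
is nonconstant, $p_\rho-2$ and $p_\rho+2$ cannot both be monomials. Hence
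$p_\rho(e^{t_0/2})=\pm2$ for some $t_0\in\C$. Choose integers $n$ and $k$
so that
$$t_1=t_0-nL(\rho)+4\pi ik$$
satisfies $|\re t_1|\le\ell$ and $|\im t_1|\le2\pi$. By (T2), the simple
closed curve $\tw^n\beta$ is parabolic for $\Phi_{t_1}(\rho)$. This point
therefore lies outside $B_2$, and \eqref{eq:Slow} gives
$$\ell\,(\ell+2\pi)\ge c.$$
So $\ell$ is bounded below independently of $\gamma$. By the second
inequality, the same is true at every point of $B_2$.
\end{proof}

\subsection{Changing the marking}

\begin{proposition}\label{prop:Marking}
There are compact sets $K\subset\T(S)$ and $\K'\subset\X'(S)$ with the
following property. If $X\in\T(S)$ dominates some $\rho\in B_2$, then
there is $\varphi\in\Mod(S)$ such that
$$\varphi(X)\in K\qquad\text{and}\qquad\varphi(B_2)\subset\K'.$$
The mapping classes with $\varphi(B_2)\subset\K'$ form a normal family of
holomorphic maps $B_2\to\X'(S)$.
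\end{proposition}

\begin{proof}
By \propref{prop:Lengths}, every simple closed geodesic on $X$ has length
at least $\ep$. By Mumford's compactness theorem, there is a compact set
$K$, depending only on $\ep$ and $S$, and a mapping class $\varphi$ with
$\varphi(X)\in K$. For $\rho'\in B_2$ and any simple closed curve
$\gamma$, we have
$$\ep\le\ell_{\varphi(\rho')}(\gamma)\le C\,\ell_{\varphi(\rho)}(\gamma)
\le C\,\ell_{\varphi(X)}(\gamma)\le C'\ell_{X_0}(\gamma),$$
where $C'$ depends only on $C$, $K$ and $X_0$. So \lemref{lem:Compact}
provides $\K'$. The last assertion is Montel's theorem, since $\K'$ is a
compact subset of $\C^N$.
\end{proof}

\section{Plumbing near an elliptic curve}
\label{sec:Plumbing}

Here we prove that condition (3) of \thmref{thm:Main} is necessary.

\begin{proposition}\label{prop:Necessary}
If $\hol$ is a covering over an open set $U\subset\X'(S)$, then every
simple closed curve is loxodromic for every $\rho\in U$.
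\end{proposition}

Suppose to the contrary that $\gamma_1$ fails to be loxodromic somewhere
in $U$. Extend it to a pants decomposition $\gamma_1,\dots,\gamma_n$.

\subsection{Choice of a base point}
Let $A\subset\X'(S)$ be the set where either the differentials of the
functions $\tr^2\rho(\gamma_j)$ are linearly dependent, or $\rho$ is
reducible on one of the pairs of pants. This is a complex analytic subset.
It is proper because it contains no Fuchsian representation.

The function $\tr^2\rho(\gamma_1)$ is open. So there is a ball in $U$ on
which its imaginary part takes both signs and all of its real values lie
in $(0,4)$. As $A$ does not disconnect this ball, the function takes a
value in $(0,4)$ at a point outside $A$. Near that point we can vary the
other traces independently. We obtain $\rho_*\in U\setminus A$ such that
$$\tr^2\rho_*(\gamma_1)\in(0,4),\qquad
\tr^2\rho_*(\gamma_j)\notin\mathbb R\quad\text{for }j\ge2.$$

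On a small ball $B\subset U\setminus A$ about $\rho_*$, write
$$\tr\rho(\gamma_j)=-2\cos\pi\theta_j(\rho),$$
where $\theta_j$ is holomorphic and $2\theta_j\notin\Z$. For $j\ge2$ the
number $\theta_j$ is not real, and after a change of sign we can assume
that $\im(1/\theta_j)>0$ on $B$. The number $\theta_1(\rho_*)$ is real and
nonzero, and $d\theta_1\neq0$.

\subsection{Explicit sheets}
Consider a pair of pants with boundary curves $\gamma_a,\gamma_b,\gamma_c$,
not necessarily distinct. On the thrice-punctured sphere there is a unique
projective structure whose Schwarzian derivative $\psi$ has leading term
$(1-\theta^2)/(2x^2)$ at each puncture. Here $x$ is a local coordinate,
and $\theta$ is $\theta_a$, $\theta_b$ or $\theta_c$ respectively. The
associated equation $u''+\frac12\psi u=0$ is hypergeometric, with local
exponents $(1\pm\theta)/2$. Its monodromy in $\SL$ therefore has boundary
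traces $-2\cos\pi\theta$. An irreducible representation of the pants group
is determined up to conjugacy by its three boundary traces. So this
monodromy is conjugate to the restriction of $\rho$.

Since $\theta\notin\Z$, the ratio of the two Frobenius solutions at a
puncture has the form $z^\theta$ for a local coordinate $z$, which depends
holomorphically on $\rho$. Let $z_j$ and $z_j'$ be these coordinates at
the two punctures corresponding to $\gamma_j$. After shrinking $B$, there
is $M$ such that, whenever $\im\zeta_j>M$ for all $j$, we can plumb the
spheres together by the identifications
$$z_jz_j'=e^{2\pi i\zeta_j}.$$
The numbers $\zeta_j$ also determine a marking. In the projective
coordinates $w=z_j^{\theta_j}$ and $w'=(z_j')^{\theta_j}$, the gluing is
the M\"obius map $ww'=e^{2\pi i\theta_j\zeta_j}$. We thus obtain a
projective structure $Z(\rho,\zeta)\in\P(S)$, which depends continuously
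on $\rho$ and $\zeta$.

The holonomy of $Z(\rho,\zeta)$ is conjugate to $\rho$ on each pair of
pants. It therefore differs from $\rho$ by an element of the centralizer
of each $\rho(\gamma_j)$ in $\PSL$, inserted at that curve. This
centralizer is $\C^*$, because $2\theta_j\notin\Z$, and the gluing
depends on $\zeta_j$ through the multiplier $e^{2\pi i\theta_j\zeta_j}$.
Comparing with the gluing in $\rho$ gives holomorphic functions $b_j$ on
$B$ such that
$$\hol Z(\rho,\zeta)=\rho\qquad\text{if}\qquad
e^{2\pi i\theta_j\zeta_j}=e^{2\pi ib_j(\rho)}\ \text{ for all }j.$$
For each positive integer $k$, set
\begin{equation}\label{eq:Sheets}
Z_k(\rho)=Z\big(\rho,\zeta^{k}(\rho)\big),\qquad
\zeta^k_j(\rho)=\frac{k+b_j(\rho)}{\theta_j(\rho)}.
\end{equation}
On any compact subset of $B\cap\{\im(1/\theta_1)>0\}$ and for all large
$k$, this is defined and is a continuous section of $\hol$.

\subsection{The Schwarz lemma}

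\begin{proof}[Proof of \propref{prop:Necessary}]
Choose a path $\rho_s$, $0\le s\le1$, in $B$ with $\rho_1=\rho_*$ and
$\im(1/\theta_1(\rho_s))>0$ for $s<1$. Let $d$ be its diameter in the
Kobayashi metric of $B$.

Fix $s<1$ and take $k$ large. Since $\hol$ is a covering over the ball
$B$, it has a holomorphic section $\sigma_k$ on $B$ through $Z_k(\rho_0)$.
By uniqueness of lifts, $\sigma_k(\rho_s)=Z_k(\rho_s)$. The holomorphic
map $\pi\circ\sigma_k$ does not increase Kobayashi distance, so
$$d_\T\big(\pi Z_k(\rho_0),\,\pi Z_k(\rho_s)\big)\le d.$$
Hence the hyperbolic lengths of $\gamma_1$ on these two surfaces differ by
a factor of at most $e^{2d}$ \cite{wolpert-spectra}.

As all the $\im\zeta_j$ tend to infinity, the hyperbolic length of
$\gamma_1$ on the plumbed surface is $(1+o(1))\pi/\im\zeta_1$
\cite{wolpert-plumbing}. Using \eqref{eq:Sheets} and letting
$k\to\infty$, we get
$$\im\frac1{\theta_1(\rho_s)}\ \ge\ e^{-2d}\,\im\frac1{\theta_1(\rho_0)}.$$
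The right side is positive and independent of $s$, while the left side
tends to $0$ as $s\to1$. This contradiction proves the proposition.
\end{proof}

\section{Conclusion of proof}
\label{sec:Conclusion}

\begin{proof}[Proof of \thmref{thm:Main}]
\propref{prop:Necessary} shows that (1) implies (3), and clearly (3)
implies (2). Assume (2). Let $\rho_0\in U$, and take a chart centered at
$\rho_0$ as in \secref{sec:Stable}. Let $K$ and $\K'$ be given by
\propref{prop:Marking}, and let $\delta$ be the constant of
\thmref{thm:Inverse} for $K$. By equicontinuity, there is $r\in(0,1)$ such
that every mapping class with $\varphi(B_2)\subset\K'$ sends $B_r$ to a
set of diameter less than $\delta$.

Let $Z=\Gr(\lambda,X)$ be any projective structure with $\hol(Z)\in B_r$.
Since $X$ dominates $\hol(Z)$, there is a mapping class $\varphi$ with
$\varphi(X)\in K$ and $\varphi(B_2)\subset\K'$. By \thmref{thm:Inverse},
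there is a holomorphic section $\sigma$ of $\hol$ through $\varphi(Z)$
whose domain contains $\varphi(B_r)$. Then
$\varphi^{-1}\circ\sigma\circ\varphi$ is a section through $Z$ defined on
all of $B_r$.

So $\hol^{-1}(B_r)$, which is nonempty by \cite{GKM}, is a union of images
of sections over $B_r$. These images are open, and any two are equal or
disjoint because $B_r$ is connected. Thus $B_r$ is evenly covered.
\end{proof}

\begin{proof}[Proof of \thmref{thm:Paths}]
Suppose $X_{t_n}$ lies in a compact set $K$ for some sequence $t_n\to1$.
Take $\K$ and $\delta$ from \thmref{thm:Inverse}. For large $n$, both
$\rho$ and the path $\hol(Z_t)$, $t\ge t_n$, lie in the
$\delta$--neighborhood of $\hol(Z_{t_n})$. Let $\sigma$ be the section
through $Z_{t_n}$ on this neighborhood. By uniqueness of lifts,
$Z_t=\sigma(\hol Z_t)$ for $t\ge t_n$, and so $Z_t\to\sigma(\rho)$.

If $\rho\in\X'(S)\setminus\B(S)$, then $\rho$ has an evenly covered
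neighborhood by \thmref{thm:Main}, and again $Z_t$ converges. This proves
the first assertion.

Finally, suppose that a ball $U\subset\X'(S)$ contains no limit of the
holonomy of a divergent path. Then every path in $U$ lifts, starting from
any point over its initial point. A local homeomorphism between manifolds
with this property is a covering. By \thmref{thm:Main}, the ball $U$ is
disjoint from $\B(S)$.
\end{proof}

\section{The domain of discontinuity}
\label{sec:Mod}

\begin{proof}[Proof of \thmref{thm:Mod}]
No simple closed curve is parabolic on $\D(S)$. So by
\propref{prop:Lengths}, the infimum in the definition of $\D(S)$ is
locally bounded below. The ratios $\ell_\rho(\gamma)/\ell_{X_0}(\gamma)$
are also locally bounded above. Hence, for a compact set $E\subset\D(S)$,
there is $C$ such that $\varphi(E)\cap E\neq\emptyset$ implies
$\ell_{\varphi(X_0)}(\gamma)\le C\ell_{X_0}(\gamma)$ for all simple
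$\gamma$. Only finitely many mapping classes satisfy this, so the action
on $\D(S)$ is properly discontinuous.

Now let $U\subset\X'(S)$ be an invariant open set on which the action is
properly discontinuous. Suppose a simple closed curve $\gamma$ is
parabolic at some point of $U$. Since $\tr^2\rho(\gamma)$ is an open
function, it takes the value $4\cos^2(\pi/k)$ in $U$ for some large $k$.
At that point $\rho(\gamma)$ has order $k$ in $\PSL$, so the character is
fixed by $\tw^k$ and has infinite stabilizer. This is impossible.
Therefore the results of \secref{sec:Stable} apply to any chart
$B_3\subset U$.

Choose $\rho\in B_1$ that is irreducible on every essential pair of pants
in $S$. This excludes only countably many proper analytic subsets. Suppose
there are simple closed curves $\gamma_n$ with
$\ell_\rho(\gamma_n)/\ell_{X_0}(\gamma_n)\to0$. Extend $\gamma_n$ to a
pants decomposition, and then to a maximal lamination by adding three
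spiraling leaves in each pair of pants. The closed leaves are loxodromic
by \lemref{lem:Loxodromic}. By irreducibility, the vertices of each
complementary triangle correspond to three distinct fixed points in
$\Chat$. So the lamination is realized by a $\rho$--equivariant pleated
plane (see \cite{bonahon}). Its induced metric $X_n$ dominates $\rho$ and
satisfies $\ell_{X_n}(\gamma_n)=\ell_\rho(\gamma_n)$. In particular $X_n$
tends to infinity in $\T(S)$.

Let $\varphi_n$ be the mapping class given by \propref{prop:Marking} for
$X_n$. Since $\varphi_n(X_n)\in K$, we can pass to a subsequence in which
the $\varphi_n$ are distinct. We can also assume that they converge on
$B_2$ to a holomorphic map $\varphi_\infty\from B_2\to\X'(S)$. This limit
preserves the symplectic form, so it is a local biholomorphism. Hence
$\varphi_n(B_1)$ contains $\varphi_\infty(\rho)$ for all large $n$. Thus
$\varphi_n^{-1}\varphi_m(B_1)$ meets $B_1$ for all large $m$ and $n$,
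which contradicts proper discontinuity.

So $\inf_\gamma\ell_\rho(\gamma)/\ell_{X_0}(\gamma)>0$. By
\propref{prop:Lengths}, the same holds throughout $B_2$, and we conclude
that $U\subset\D(S)$.
\end{proof}

\section{Grafting does not extend to quasi-Fuchsian space}
\label{sec:Grafting}

In this section we prove \thmref{thm:Grafting}. We write $Q(X,Y)$ for the
quasi-Fuchsian group with top surface $X$ and bottom surface $Y$, and
$\Omega^+$ and $\Omega^-$ for the corresponding components of its domain
of discontinuity. Let $Z(X,Y)\in\P(S)$ be the projective structure on the
top surface.

Fix a simple closed curve $\gamma$. Its complex length $L$ is a
holomorphic function on $\QF(S)$, and we take the branch that is real and
positive on the Fuchsian locus. Let $V$ be the generator of the twist flow
$\Phi_t$, lifted to $\P(S)$ by $\hol$, and put
$$V^+(X,Y)=d\pi\big(V(Z(X,Y))\big)\in T_X\T(S),\qquad W^+=L\,V^+.$$
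With a suitable choice of sign, the holonomy of $\Gr(t\gamma,X)$ is
obtained by applying $\Phi_{it}$ to the Fuchsian representation of $X$.

\subsection{Vector fields that do not expand}
The function $d_\T$ is $C^1$ off the diagonal \cite{earle}. Let $\Cone$ be
the set of holomorphic vector fields $\xi$ on $\T(S)$ such that, for all
$X\ne X'$, the derivative of $d_\T$ at $(X,X')$ in the direction
$(\xi(X),\xi(X'))$ is nonpositive. This set is closed under multiplication
by positive numbers and under locally uniform limits.

\begin{lemma}\label{lem:Cone}
If $\xi$ and $-\xi$ both belong to $\Cone$, then $\xi=0$.
\end{lemma}

\begin{proof}
The local flow of $\xi$ preserves distances. So its orbits have constant
speed, and since $d_\T$ is complete, they exist for all time. The flow is
then a one-parameter group of biholomorphisms of $\T(S)$, and so it is
trivial.
\end{proof}

\begin{lemma}\label{lem:Dissipative}
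If $t_k\gamma\in\E$ for a sequence of positive numbers $t_k\to0$, then
$iV^+(\cdot,Y)\in\Cone$ for every $Y$.
\end{lemma}

\begin{proof}
Let $G_k\from\QF(S)\to\T(S)$ be the extension of $\gr(t_k\gamma,\cdot)$.
Given $X,X'$ and $Y$, choose a connected, relatively compact open set
$O\subset\QF(S)$ that contains $Q(X,Y)$ and $Q(X',Y)$ and meets the
Fuchsian locus. For large $k$ we have $\Phi_{it}(O)\subset\QF(S)$ whenever
$0\le t\le t_k$.

By uniqueness of lifts, the top surface of $\Phi_{it_k}(\rho)$ is
$G_k(\rho)$ for Fuchsian $\rho\in O$. The Fuchsian locus is totally real
of maximal dimension, so this holds for all $\rho\in O$. Therefore
$G_k(\cdot,Y)$ moves $X$ and $X'$ by $it_kV^+(\cdot,Y)+O(t_k^2)$. Being
holomorphic, it does not increase $d_\T(X,X')$. Now let $k\to\infty$.
\end{proof}

\subsection{Pinching the bottom surface}
Fix a bottom surface $Y$. For $\re\zeta>0$, let $Y_\zeta$ be obtained from
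$Y$ by inserting along $\gamma$ a flat cylinder of modulus $\re\zeta$,
glued in with $\im\zeta$ full twists. With the appropriate direction of
twisting, $Q(X,Y_\zeta)$ is holomorphic in $\zeta$ \cite{mcmullen-eq}. All
limits below are taken as $\zeta\to\infty$ in a sector
$|\arg\zeta|\le\theta_0<\pi/2$.

\begin{lemma}\label{lem:Angle}
The function $h(X,\zeta)=2\pi/L(Q(X,Y_\zeta))$ satisfies
$h(X,\zeta)/\zeta\to c$ locally uniformly in $X$, for a real constant
$c\ge1$.
\end{lemma}

\begin{proof}
The inserted cylinder embeds in the torus $\C/(L\Z+2\pi i\Z)$, which is
the quotient by $\gamma$ of the complement of its fixed points. Its core
curve lies in the class of $L$. Comparing length and area gives
$$\re\zeta\le\frac{2\pi\re L}{|L|^2}=\re h(X,\zeta).$$
By the Julia--Carath\'eodory theorem for the right half-plane,
$h(X,\zeta)/\zeta$ tends to a finite real number $c(X)\ge1$. The functions
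$h(\cdot,\zeta)/|\zeta|$ take values in a half-plane, so they form a
normal family. Hence the convergence is locally uniform and $c$ is
holomorphic. Being real, it is constant.
\end{proof}

\begin{lemma}\label{lem:Limit}
The vector fields $W^+(\cdot,Y_\zeta)$ converge locally uniformly to a
holomorphic vector field $W^+_\infty$ on $\T(S)$, which is not identically
zero.
\end{lemma}

\begin{proof}
We first show that $Z(X,Y_\zeta)$ converges, using an estimate of the kind
found in \cite{mcmullen-cusps}. Normalize so that $\infty$ is in the limit
set. An infinitesimal Beltrami differential $\mu$ on the bottom surface
changes the Schwarzian of $Z(X,Y_\zeta)$ by
$$\dot\psi(z)=-\frac6\pi\int_{\Omega^-}\frac{\mu(w)}{(w-z)^4}\,dA(w),
\qquad z\in\Omega^+.$$
Let $d(w)$ be the Euclidean distance from $w$ to the limit set. Then
$\int_{\Omega^+}|w-z|^{-4}dA(z)\le\pi/d(w)^2$. By the Koebe theorem,
$1/d(w)$ is at most twice the hyperbolic density of $\Omega^-$. The kernel
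is invariant under the group, so exchanging the integrals gives
$$\int_X|\dot\psi|\le24\int_{Y_\zeta}|\mu|\,dA_{\mathrm{hyp}}.$$
The derivative of $Y_\zeta$ with respect to $\zeta$ is represented by a
Beltrami differential of size $O(1/\re\zeta)$, supported in the middle
half of the cylinder. By the Schwarz lemma, this region has hyperbolic
area at most $2\pi/\re\zeta$. So $\int_X|\dot\psi|=O((\re\zeta)^{-2})$,
uniformly in $X$. It follows that $Z(X,Y_\zeta)$ converges, locally
uniformly in $X$, to a holomorphic section $Z_\infty(X)$ of $\pi$.

By \lemref{lem:Angle} we have $L\to0$. Near $L=0$, the quantity $L^2/2$ is
a holomorphic function of $\tr^2\rho(\gamma)$. By (T1), its Hamiltonian
vector field is $LV$. This field therefore extends holomorphically to a
neighborhood of $Z_\infty(X)$. Applying $d\pi$ proves the convergence of
$W^+$.

To see that the limit is nonzero, take $X$ to carry a Jenkins--Strebel
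differential $q=du^2$ with a single cylinder $\{|\im u|<M\}/\Z$, whose
core is $\gamma$. Normalize so that $\gamma$ acts by $z\mapsto e^Lz$. On
the corresponding strip in $\Omega^+$, the function $F(u)=(\log z)/L$ is
univalent and satisfies $F(u+1)=F(u)+1$. By the Koebe distortion theorem,
$F'(u)/F'(0)$ is close to $1$ for $u\in[0,1]$ when $M$ is large. Since
$\int_0^1F'\,du=1$, we can fix $M$ so that $|1/F'-1|\le\frac12$ on
$[0,1]$, for every bottom surface.

The deformation $W^+$ cuts $X$ along the core of the cylinder and reglues
by the flow of $Lz\,\partial_z=\partial_u/F'$. Up to sign, it is
represented by the Beltrami differential $\bar\partial\chi/F'$, where
$\chi$ is a function of $\im u$ that increases from $0$ to $1$ across the
cylinder. Hence
$$|\langle W^+,q\rangle|
=\left|\int\frac{\bar\partial\chi}{F'}\,dA\right|
=\frac12\left|\int_0^1\frac{du}{F'(u)}\right|\ge\frac14 .$$
The same bound holds for $W_\infty^+(X)$.
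\end{proof}

\subsection{Proof of the non-extension theorem}

\begin{proof}[Proof of \thmref{thm:Grafting}]
Suppose $t_k\gamma\in\E$ for a sequence of positive numbers $t_k\to0$. Fix
$\theta\in(-\pi/2,\pi/2)$ and put $\zeta=Re^{i\theta}$. By
\lemref{lem:Dissipative}, the vector field
$$\frac{2\pi}{R}\,iV^+(\cdot,Y_\zeta)
=i\,\frac{h(\cdot,\zeta)}{R}\,W^+(\cdot,Y_\zeta)$$
belongs to $\Cone$. Let $R\to\infty$. Lemmas~\ref{lem:Angle}
and~\ref{lem:Limit} give $ie^{i\theta}W_\infty^+\in\Cone$. Letting
$\theta\to\pm\pi/2$, we find that both $W_\infty^+$ and $-W_\infty^+$
belong to $\Cone$. Since $W_\infty^+\ne0$, this contradicts
\lemref{lem:Cone}. So $t\gamma\notin\E$ for all small $t>0$.

Next suppose $\lambda_k\in\E$ and $\lambda_k\to\lambda$. The corresponding
extensions do not increase Kobayashi distance, and they converge on the
Fuchsian locus by continuity of grafting. So a subsequence converges to a
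holomorphic extension of $\gr(\lambda,\cdot)$. Thus $\E$ is closed. It is
also invariant under $\Mod(S)$, and we have just seen that it is not all
of $\ML(S)$.

Finally, by the classification of orbit closures of Lindenstrauss and
Mirzakhani \cite{LM}, the $\Mod(S)$--orbit of a nonzero measured
lamination without closed leaves is dense in $\ML(S)$. Such a lamination
therefore cannot belong to $\E$.
\end{proof}

\end{document}
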